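\documentclass[reqno,12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\En}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\tf}{\tilde f}

\begin{document}

\begin{titlepage}
\begin{center}
{\bf\Large On Lanford's a priori bound and the size of collisional clusters for hard spheres over long times}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{2cm}
\noindent{\bf Abstract.}
For hard spheres of diameter $\e$ in the Boltzmann--Grad limit, Lanford's pointwise bound on the correlation functions controls both the propagation of chaos and the size of backward clusters. Away from equilibrium and from vacuum, it has been available only for a fraction of the mean free time. We prove it on every time interval on which the Boltzmann equation has a continuous solution with Gaussian decay. The bound holds up to order $\e^{-1/100}$, after removing a set of initial configurations of vanishing probability. Under this conditioning, backward clusters have exponential tails arbitrarily far from equilibrium, and the $L^1$ convergence of Deng, Hani and Ma improves to every $L^p$, $p<\infty$. For data at distance $\delta$ from a Maxwellian we prove the bound at all orders, with no exceptional set, up to times of order $\log(1/\delta)$.

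\vspace{0.5cm}
\noindent{\bf Keywords.} Hard spheres; Boltzmann--Grad limit; a priori estimate; correlation error; backward cluster.
\thispagestyle{empty}
\end{titlepage}

\section{Introduction}

Lanford's derivation of the Boltzmann equation \cite{Lanford} rests on an estimate of the correlation functions of the gas,
\begin{equation}\label{lanford}
f^\e_j(t,z_1,\dots,z_j)\le a^j\,e^{-b\sum_i|v_i|^2},
\end{equation}
with $a,b>0$ independent of the diameter $\e$. This estimate is the only source of the restriction to short times, since the rest of his argument can be continued for as long as \eqref{lanford} holds. It is also the hypothesis under which Pulvirenti and Simonella \cite{PS} bound, out of equilibrium, the number of particles that influence a given one. For long times it is known for a rare cloud in vacuum \cite{IP}, and for measures dominated by a fixed multiple of the equilibrium measure \cite{BLLS,BGSR}. The time restriction in Lanford's theorem was removed by Deng, Hani and Ma \cite{DHM1,DHM2} with a method that bypasses \eqref{lanford} and gives convergence in $L^1$. Our purpose is to prove the pointwise estimate itself on the whole lifespan of a regular solution of the Boltzmann equation.

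The model is introduced below. Section \ref{sec:main} contains the results, and Section \ref{sec:heur} explains the mechanism behind them. The main theorem is proved in Section \ref{sec:proof}. A sharper statement near equilibrium is proved in Section \ref{sec:eq}.

\subsection{Correlation functions and backward clusters}

We consider identical hard spheres of diameter $\e$ on $\TT^3=\R^3/\mathbb Z^3$. We write $z=(x,v)$, $Z_j=(z_1,\dots,z_j)$ and
$$\En(Z_j)=\sum_{i=1}^j|v_i|^2 .$$
The phase space $\mathcal M_j$ is defined by $|x_i-x_k|>\e$ for $i\ne k$. The spheres move freely until two of them touch. If $\omega$ is the unit vector joining their centres, their velocities $v,v_*$ are then changed to
$$v'=v+[\omega\cdot(v_*-v)]\,\omega,\qquad v_*'=v_*-[\omega\cdot(v_*-v)]\,\omega .$$
The resulting flow $\Phi^t$ is defined almost everywhere and preserves volume \cite{Alexander,CIP}. Pointwise statements about densities, including uniform convergence, are understood up to null sets.

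The initial measure $\PP$ is grand canonical. Its density on $\mathcal M_N$ is
\begin{equation}\label{gc}
\frac1{\mathcal Z}\frac{\mu^N}{N!}\prod_{i=1}^Nf_0(z_i),\qquad \mu\e^2=1 .
\end{equation}
The correlation functions are defined by
$$\int\varphi\, f^\e_j(t)\,dZ_j=\mu^{-j}\,\EE\sum_{i_1,\dots,i_j\ \mathrm{distinct}}\varphi\big(z_{i_1}(t),\dots,z_{i_j}(t)\big).$$
If $Y$ is the set of centres of a sample of \eqref{gc}, then on $\mathcal M_j$
\begin{equation}\label{init}
f^\e_j(0,Z_j)=f_0^{\otimes j}(Z_j)\ \PP\big(\mathrm{dist}(x_i,Y)>\e\ \text{ for all } i\le j\big).
\end{equation}
The limiting dynamics is the Boltzmann equation
\begin{equation}\label{boltz}
(\partial_t+v\cdot\nabla_x)f=\int_{\R^3\times\mathbb S^2}[\omega\cdot(v_*-v)]_+\big(f(v')f(v_*')-f(v)f(v_*)\big)\,dv_*\,d\omega,\quad f(0)=f_0 .
\end{equation}
For short times, Lanford proved that $f_j^\e\to f^{\otimes j}$ uniformly on compact subsets of
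$$\Omega_j=\big\{(t,Z_j):\ x_i-sv_i\ne x_k-sv_k\ \text{ for all } i\ne k,\ s\in[0,t]\big\}.$$

Choose a group of particles at time $t$, called \emph{roots}, and follow it backwards down to a time $s$. Whenever a member collides with a particle outside the group, that particle is added and followed from then on. The pieces of trajectory so obtained form the \emph{backward cluster} of the roots in $[s,t]$. A collision that adds a particle is a \emph{creation}. For a single root $i$ and $s=0$, the number of creations is denoted by $|BC(i)|$. This notion comes from \cite{APST}. In \cite{PS} it is shown that $|BC(i)|$ has a stretched exponential tail, uniformly in $\e$, at equilibrium or whenever \eqref{lanford} is assumed.

Let us recall what is known for long times in the nonlinear setting; see \cite{BGSS} for a survey. The theorems of \cite{DHM1,DHM2} give $\|f_j^\e-f^{\otimes j}\|_{L^1(\mathcal M_j)}\le\e^\vartheta$ for $j\le|\log\e|$ and some $\vartheta>0$, as long as $f$ has a Gaussian bound. They have been extended to short-range potentials in \cite{DJW} and, by a different expansion, in \cite{OAI}. These results too are in $L^1$. Such an estimate does not see the configurations in which particles are about to collide, which are the ones entering the BBGKY hierarchy. Nor does it yield \eqref{lanford} by a conditioning of vanishing cost, because a typical configuration may contain as many as $\e^\vartheta\mu^j$ exceptional $j$-tuples.

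\section{Main results}\label{sec:main}

Let $T>0$ be arbitrary, and let $f$ be a continuous mild solution of \eqref{boltz} with
\begin{equation}\label{hyp}
0\le f(t,x,v)\le Ae^{-\beta|v|^2},\qquad t\in[0,T],
\end{equation}
for some $A\ge1$ and $\beta>0$.

\begin{thm}\label{thm}
There are a constant $a=a(A,\beta,T)$ and, for small $\e$, a set $\cG$ of initial configurations with $\PP(\cG)\ge1-\sqrt\e$, with the following properties. Let $g^\e_j$ be the correlation functions of the hard-sphere gas with initial measure $\PP(\,\cdot\,|\,\cG)$.
\begin{itemize}
\item[(i)] For all $t\in[0,T]$ and $j\le\e^{-1/100}$,
\begin{equation}\label{main}
g_j^\e(t,Z_j)\le a^j\,e^{-\frac\beta2\En(Z_j)} .
\end{equation}
\item[(ii)] For fixed $j$ and $1\le p<\infty$, $g_j^\e(t)\to f(t)^{\otimes j}$ in $L^p$, uniformly in $t\le T$. Moreover $(g_j^\e-f^{\otimes j})_+\to0$ uniformly on compact subsets of $\Omega_j\cap\{t\le T\}$.
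\end{itemize}
\end{thm}

The set $\cG$ is explicit. In Section \ref{sec:trim} we give a rule that erases a particle when its recent backward cluster is exceptional, and $\cG$ is the event that the rule is never applied. We prove that the correlation functions of the surviving particles, under the original measure $\PP$, satisfy both conclusions of Lanford's theorem on $[0,T]$: the bound \eqref{main}, and two-sided uniform convergence on compact subsets of $\Omega_j$.

Theorem \ref{thm} supplies the estimate that was assumed in \cite{PS}.

\begin{cor}\label{cor}
There are $C,c>0$ such that, for small $\e$, the backward clusters at any time $t\le T$ satisfy
$$\mu^{-1}\,\EE\big[\#\{i:|BC(i)|\ge k\}\,\big|\,\cG\big]\le Ce^{-ck},\qquad k\ge0 .$$
In particular their conditional mean cardinality is bounded uniformly in $\e$.
\end{cor}

We do not know whether, for large data, the conditioning or the restriction on $j$ in \eqref{main} can be dropped. Both can be dropped near equilibrium. Let $M_\beta(v)=(\beta/\pi)^{3/2}e^{-\beta|v|^2}$.

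\begin{thm}\label{thm:eq}
There is $C=C(\beta)$ with the following property. Suppose that $f_0$ is measurable, $e^{-\delta}\le f_0/M_\beta\le e^\delta$, and $\theta:=\delta e^{C(1+T)}\le\min(1,\beta/4)$. Then for all $\e<1/4$, all $j\ge1$ and all $t\le T$,
\begin{equation}\label{eqbound}
f_j^\e(t,Z_j)\le\prod_{i=1}^jM_\beta(v_i)\,e^{\theta(1+|v_i|^2)} .
\end{equation}
If in addition \eqref{boltz} has a continuous mild solution with a Gaussian bound on $[0,T]$, then $f^\e_j\to f^{\otimes j}$ uniformly on compact subsets of $\Omega_j\cap\{t\le T\}$.
\end{thm}

Here $\delta$ does not depend on $\e$, so the initial measure is asymptotically singular with respect to equilibrium.

The proofs do not use the results of \cite{DHM1,DHM2}. In particular they give a short proof of the long-time validity of \eqref{boltz} on the torus, although without a rate. We do borrow three ideas from those papers: to use the bound on $f$ afresh in each time window, to gain a small factor for a positive fraction of the particles in a cumulant, and to truncate the dynamics. We combine them with the pruning of collision trees of \cite{BGSR}, a version of which is used in \cite{PS}, and with the correlation errors of \cite{PS17}.

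\subsection{A heuristic argument}\label{sec:heur}

Suppose that $f_n^\e(s)\le a^n$ for all $n$, and ignore velocities. Summing over the backward clusters in $[s,s+\tau]$ gives
$$f_j^\e(s+\tau)\le\sum_{n\ge j}(Ca)^n\tau^{n-j}.$$
This requires $\tau<1/(Ca)$, and it returns a larger value of $a$. The successive time steps are therefore summable.

Only the terms with $n\gg j$ decide convergence. In those terms almost all of the $n$ particles have been produced by creations with random parameters, so their pasts should be nearly independent. If all but $\kappa n$ of them factorize, then $a^n$ can be replaced by $A^na^{\kappa n}$, with $A$ as in \eqref{hyp}. For small $\kappa$ this is at most $(2A)^n$, however large $a$ may be. The constant $a$ still grows at each step, but $\tau$ no longer depends on it.

A failure of factorization forces some branch of the cluster to meet another trajectory. Until its \emph{first} such encounter the branch has no effect on the other particles. The encounter is thus a constraint on the parameters of that branch alone, and this holds however complicated the remaining motion is. The constraint has small measure unless the encounter occurs immediately after the branch is created. The erasure rule serves to limit the number of these immediate encounters.

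\section{Proof of Theorem \ref{thm}}\label{sec:proof}

Section \ref{sec:hist} collects estimates on integrals over collision histories. In Section \ref{sec:trim} we define the erasure rule and expand the correlation functions of the surviving particles. The induction step is carried out in Section \ref{sec:large}, with a geometric lemma proved in Section \ref{sec:enc}. In Section \ref{sec:prob} we show that erasures are unlikely, and in Section \ref{sec:end} we conclude.

\subsection{Integrals over histories}\label{sec:hist}

Fix $j$ roots in the state $Z_j$ at time $t\le T$. A \emph{history} with $m$ creations and $n=j+m$ particles is given by
$$k_i\in\{1,\dots,j+i-1\},\quad t>t_1>\dots>t_m>0,\quad\omega_i\in\mathbb S^2,\quad v_{j+i}\in\R^3\qquad(1\le i\le m).$$
The sequence $(k_i)$ is its \emph{tree}. We denote by $d\Lambda$ the sum over trees and the integral over the other variables.

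The \emph{flow} of a history is constructed backwards from $Z_j$. The particles present move as hard spheres. At time $t_i$, particle $j+i$ is added with velocity $v_{j+i}$ at the position $x_{k_i}(t_i)+\e\omega_i$, next to its \emph{parent} $k_i$. If $\eta_i$ is the velocity of the parent at time $t_i^+$, we set
$$B_i=\omega_i\cdot(v_{j+i}-\eta_i),$$
with the convention $B_i=0$ if the new particle overlaps another one. When $B_i>0$ the pair is outgoing and collides at once. When $B_i<0$ no collision takes place. The state at time $s$ is written $Z_n(s)$, and $\En(Z_n(s))=\En(Z_j)+\sum_i|v_{j+i}|^2$. A history is \emph{positive} if all $B_i>0$. Backward clusters are flows of positive histories. When we speak of histories, ``first'' and ``last'' refer to the backward order.

Set
$$d\nu=e^{-\frac\beta2\sum_i|v_{j+i}|^2}\,d\Lambda,\qquad\En=\En(Z_j).$$

\begin{lem}\label{lem:w}
(a) There is $C_0=C_0(\beta)$ such that, for $p\in\{0,1,2\}$ and any set $\mathcal T\subset\R^m$ of creation times,
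\begin{equation}\label{w1}
\int_{\mathcal T}\prod_i|B_i|^p\,d\nu\le|\mathcal T|\,(C_0n)^m\,(1+\En/n)^{pm/2}.
\end{equation}
If the times range over an interval of length $u$, and $0<\lambda\le1$, this is at most
\begin{equation}\label{w2}
e^{n+\lambda\En}\,\big(C_0u\lambda^{-p/2}\big)^m .
\end{equation}
(b) For each $i$ let $\Theta_i\subset[0,T]$ have measure at most $\rho$ and depend only on the first $i-1$ creations. The histories with $t_i\in\Theta_i$ for at least $q$ indices have $\nu$-measure at most $C^n(n\rho)^q$, with $C=C(\beta,T)$.
\end{lem}

By \eqref{w2} with $p=2$ and the Cauchy--Schwarz inequality, every set $\cA$ of histories with $n$ particles satisfies
\begin{equation}\label{cs}
\int_{\cA}\prod_i|B_i|\,d\nu\le C^n e^{\lambda\En}\,\nu(\cA)^{1/2},\qquad C=C(\beta,T,\lambda).
\end{equation}

Next we define the pruning. Given $a\ge1$, let $h=(8e^3C_0a)^{-1}$. Starting from $t$, cut $[0,t]$ into intervals of length $h$, the last one possibly shorter, and number them $r=1,2,\dots$ Fix an integer $\ell\ge j+\En$. The construction of a history is interrupted as soon as $2^r\ell$ creations have occurred in the $r$-th interval, for some $r$. A history is \emph{stopped} if this happens for the first time at its last creation, and \emph{complete} if it never happens. In both cases
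$$n\le Q\ell,\qquad Q:=2^{T/h+2}.$$

\begin{lem}\label{lem:prune}
$\displaystyle\sum_m a^m\int_{\mathrm{stopped}}\prod_i|B_i|\,d\nu\le e^{-\ell}$.
\end{lem}

Both lemmas are proved in the Appendix. They use only conservation of energy. Hence they remain true if some pairs of particles pass through each other, or if some particles are removed along the way.

\subsection{The trimmed gas}\label{sec:trim}

Fix an integer $k_*$ so large that $\tau=T/k_*$ and $\lambda=\beta/(4k_*)$ satisfy
\begin{equation}\label{tau}
\lambda\le1,\qquad C_0\,\tau\lambda^{-1/2}\le(32eA)^{-2}.
\end{equation}
The \emph{$k$-th window} is $(k\tau,(k+1)\tau]$, for $0\le k<k_*$. Put
$$V=\log(1/\e),\qquad L=10V,\qquad s_0=\e^{9/10}.$$
For $t$ in the $k$-th window, the \emph{window cluster} of a group of particles is its backward cluster in $[k\tau,t]$. A creation of this cluster at time $\sigma$ is \emph{hasty} if $\sigma\le k\tau+s_0$, or if one of its two particles has another collision in $[\sigma-s_0,\sigma)$.

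Let $K_0,\dots,K_{k_*-1}$ be positive integers independent of $\e$, to be chosen in Section \ref{sec:prob}. The \emph{trimmed gas} starts from \eqref{gc} and follows the hard-sphere dynamics, with these erasures.
\begin{itemize}
\item At time zero, the particles of speed larger than $V$ are erased.
\item Immediately after a collision in the $k$-th window, both colliding particles are erased unless the following \emph{test} is passed: both speeds are at most $V$, and the window cluster of either particle has at most $L$ particles and at most $K_k$ hasty creations.
\end{itemize}
Let $\cG$ be the event that nothing is erased up to time $T$. Let $\tf_j$ be the correlation functions of the surviving particles. Their values up to time $k\tau$ do not depend on $K_k,K_{k+1},\dots$

The cluster of a group is the union of the clusters of its members, and each of its creations is a creation for at least one member. Consequently,
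\begin{equation}\label{adm}
\begin{array}{c}\text{the window cluster of $j$ surviving particles has at most $Lj$ particles,}\\ \text{at most $K_kj$ hasty creations, and all speeds at most $V$.}\end{array}
\end{equation}

\begin{lem}\label{lem:rep}
(a) Suppose that, at all times of an interval, the correlation function of the $n$-tuples with some property is at most $G(\En(Z_n))$. Consider the instants at which two prescribed members of a tuple come to a prescribed distance, the tuple having had the property during a short preceding time. The expected empirical measure of these instants and states is at most $\mu^nG$ times the Liouville flux.

(b) The correlation function at time $t$ of the $j$-tuples whose backward cluster in $[s,t]$ belongs to a set $\cA$ of positive histories with $n$ particles is at most
$$\int_\cA\prod_iB_i\ \tf_n(s,Z_n(s))\,d\Lambda .$$
If the cluster is followed only until its $m$-th creation, the same holds with $\tf_n$ replaced by any bound $G(\En)$ valid at all times up to $t$.

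(c) Let $\ell\ge j+\En(Z_j)$, and suppose that $\tf_n\le a^ne^{-\frac\beta2\En}$ on $[0,t]$ for $n\le Q\ell$. Then
\begin{equation}\label{exp}
\Big|\tf_j(t,Z_j)-\sum_m\int_{\mathrm{complete}}\chi\,\prod_iB_i\ \tf_n(0,Z_n(0))\,d\Lambda\Big|\le a^je^{-\frac\beta2\En(Z_j)}e^{-\ell}.
\end{equation}
Here $\chi=1$ if every collision of the flow passes the test, with clusters computed within that flow, and $\chi=0$ otherwise. The same formula holds for a product of correlation functions. In that case each new particle belongs to the factor of its parent, particles of different factors ignore each other, and $\tf_n(0)$ is replaced by the corresponding product.

These statements also hold for the gas without erasures, with $\chi=1$.
\end{lem}

\begin{proof}
(a) Take a time grid. When the mesh is small enough, a given event of this kind is preceded by free flight of the tuple since the previous grid time. At that time the tuple lies in a cylinder, whose volume is the flux integrated over one step. Sum over the grid and apply Fatou's lemma as the mesh tends to zero.

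(b) The particles of the cluster are alive at time $s$, and afterwards they move as in the flow of the history. For a fixed tree, the map from $Z_j$ and $(t_i,\omega_i,v_{j+i})_i$ to $Z_n(s)$ is locally invertible with Jacobian $\e^{2m}\prod|B_i|$, as in \cite[Section 3.1]{PS}. The claim follows from the area formula and $\mu\e^2=1$. For the second assertion apply (a) at the $m$-th creation.

(c) We follow the pathwise derivation of the BBGKY expansion (cf.\ \cite{PS15}). Attach to each particle its window cluster as a mark. A marked tuple can be evolved \emph{in isolation}, with its internal collisions updating the marks and undergoing the test. Fix $j$ labels and a bounded function $\varphi$ of compact support. Let $\psi(\sigma)$ be the value of $\varphi$ at time $t$ when the tuple follows the trimmed gas up to time $\sigma$ and is isolated afterwards. We set $\psi(\sigma)=0$ if a member is erased. The function $\psi$ is constant except at collisions of a member with an outside particle. Therefore
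$$\psi(t)=\psi(0)+\sum_{\text{such collisions}}\big(\psi(t_1^+)-\psi(t_1^-)\big).$$
In $\psi(t_1^+)$ the collision is performed and tested. In $\psi(t_1^-)$ it is omitted. Both are functions of the incoming marked state of $j+1$ particles.

For fixed labels of these $j+1$ particles we treat the last sum in the same way. That is, we isolate them after time $\sigma$ and record the jumps in $\sigma$. We iterate, except in the terms whose times $t_1>\dots>t_m$ form a stopped sequence. We then sum over labels and take expectations.

In the terms which reach time zero, all marks are generated by the $n$ particles themselves. The change of variables in (b) turns these terms into the integral in \eqref{exp}, with $B_i>0$ for performed collisions and $B_i<0$ for omitted ones. In the stopped terms we take absolute values, drop the tests, apply (a) at time $t_m$, and make the same change of variables. Lemma \ref{lem:prune} then gives the right side of \eqref{exp}. Only finitely many orders occur, and each term is absolutely integrable by (a) and Lemma \ref{lem:w}. For a product, apply the argument to independent copies of the gas.
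\end{proof}

Set $b_k=\beta-2k\lambda$ and $J_k=\e^{-1/50}V^{-3k}$. We shall prove by induction on $k\le k_*$ that there are constants $A_k\ge A$ such that, for small $\e$,
\begin{equation}\label{Hk}
\tf_j(t,Z_j)\le A_k^j\,e^{-b_k\En(Z_j)},\qquad t\le k\tau,\quad j\le J_k .
\end{equation}
For $k=0$ this follows from \eqref{init}, with $A_0=A$. Note that $b_k\ge\beta/2$. The bound implies convergence by Lanford's argument, which we recall.

\begin{lem}\label{lem:conv}
If \eqref{Hk} holds, then $\tf_j\to f^{\otimes j}$ uniformly on compact subsets of $\Omega_j\cap\{t\le k\tau\}$.
\end{lem}

\begin{proof}
Let $(t^\e,Z_j^\e)\to(t,Z_j)\in\Omega_j$. By \eqref{hyp} and Lemma \ref{lem:prune}, the iterated Duhamel formula for $f^{\otimes j}$ gives the analogue of \eqref{exp}, with $\chi=1$ and a flow of points that interact only at creations. Both remainders are small when $\ell$ is large. It is therefore enough to compare the complete terms for fixed $\ell$.

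Parametrize the creation times by $t^\e-t_i$. For almost every history, two points of the limiting flow never coincide, apart from a parent and its child at the creation time. For undeflected roots this is the definition of $\Omega_j$. In the other cases the velocity produced at the relevant creation, or the relative velocity of parent and child, would have to lie in a null set. Also, almost surely, no $B_i$ vanishes and no creation time is a multiple of $\tau$.

For such a history and small $\e$, the hard-sphere flow has the same velocities as the limiting one up to $o(1)$, and it has no further collisions. No creation is hasty and all tests are passed. By \eqref{init} and the continuity of $f_0$, the integrands converge. Dominated convergence concludes the proof.
\end{proof}

\subsection{Estimate of large clusters}\label{sec:large}

Assume \eqref{Hk} for some $k<k_*$. Put $s=k\tau$ and let $t$ be in the $k$-th window. Define
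$$I_{j,n}(t,Z_j)=\int\prod_iB_i\ \tf_n(s,Z_n(s))\,d\Lambda .$$
The integral is over the positive histories in $[s,t]$ with $n$ particles, at most $K_kj$ hasty creations, and all speeds at most $V$. By \eqref{adm} and Lemma \ref{lem:rep}(b),
\begin{equation}\label{top}
\tf_j(t,Z_j)\le\sum_{j\le n\le Lj}I_{j,n}(t,Z_j).
\end{equation}

\begin{prop}\label{prop}
For every value of $K_k$ there is an integer $D$ such that, for small $\e$,
\begin{equation}\label{key}
I_{j,n}(t,Z_j)\le2^{-n}e^{-b_{k+1}\En(Z_j)}\qquad\text{whenever}\quad Dj\le n\le J_k/V .
\end{equation}
\end{prop}

This closes the induction. If $j\le J_{k+1}$ then $Lj\le J_k/V$. For $n<Dj$, the estimates \eqref{Hk}, \eqref{w2} and \eqref{tau} give $I_{j,n}\le(eA_k)^ne^{-b_{k+1}\En(Z_j)}$. Hence \eqref{top} yields \eqref{Hk} at rank $k+1$, with $A_{k+1}=(3A_k)^D$.

\begin{proof}
All correlation functions in this proof are evaluated at time $s$. Constants $C$ may depend on the parameters already chosen, but not on $\e$, $j$, $n$, $t$ or $Z_j$.

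\smallskip\noindent\emph{Step 1: the factorized part.}
For small $\e$,
\begin{equation}\label{f1}
\tf_1(z)\le2A\,e^{-(b_k-\lambda)|v|^2}.
\end{equation}
Indeed this follows from \eqref{Hk} when $e^{\lambda|v|^2}\ge A_k$, and from Lemma \ref{lem:conv} and \eqref{hyp} otherwise. As in \cite{PS17}, write
\begin{equation}\label{EH}
\tf_n=\sum_{H\subset\{1,\dots,n\}}E_H\prod_{i\notin H}\tf_1(z_i),\qquad
E_H=\sum_{S\subset H}(-1)^{|H\setminus S|}\,\tf_{|S|}(Z_S)\prod_{i\in H\setminus S}\tf_1(z_i),
\end{equation}
with $\tf_0=1$. By \eqref{Hk},
\begin{equation}\label{crude}
|E_H|\le(2A_k)^{|H|}e^{-b_k\En(Z_H)}.
\end{equation}
Choose $R_0$ and $\kappa\in(0,1)$ such that $e^{\lambda R_0}\ge A_k$ and $(2A_k)^\kappa\le2$. When $\En(Z_n)>R_0n$, we have $\tf_n\le e^{-(b_k-\lambda)\En(Z_n)}$. When $\En(Z_n)\le R_0n$, the terms of \eqref{EH} with $|H|\le\kappa n$ have total size at most $(8A)^ne^{-(b_k-\lambda)\En(Z_n)}$, by \eqref{f1} and \eqref{crude}. Take $D\ge2$, so that $m\ge n/2$. By \eqref{w2} and \eqref{tau}, these two parts together contribute to $I_{j,n}$ at most
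$$(8eA)^n(32eA)^{-n}e^{-(b_k-2\lambda)\En(Z_j)}=4^{-n}e^{-b_{k+1}\En(Z_j)} .$$

It remains to consider, for $|H|>\kappa n$, the integral
$$I_H=\int_{\En(Z_n(s))\le R_0n}\prod_iB_i\ |E_H|\prod_{i\notin H}\tf_1(z_i)\,d\Lambda$$
over the same histories. It vanishes unless $\En(Z_j)\le R_0n$. There are at most $2^n$ sets $H$, so it suffices to prove that
\begin{equation}\label{goal}
I_H\le3e^{-Rn},\qquad R:=\beta R_0+\log24 .
\end{equation}

\smallskip\noindent\emph{Step 2: many disjoint branches.}
The \emph{branch} of a creation $u$ consists of its parent and its new particle, both considered at times $\le t_u$, together with all their descendants through creations at times $<t_u$. It is determined by the tree. Two branches are either nested or disjoint.

For each particle of $H$ take the last creation in which it participates, and let $U$ be the set of these creations. At most $j$ particles participate in none. Thus $|U|\ge(\kappa n-j)/2\ge\kappa n/4$ if $D\ge2/\kappa$. Call $u\in U$ \emph{terminal} if its branch contains no other element of $U$. The terminal branches are disjoint, and each contains a particle of $H$. For $\gamma\in(0,1)$, call the tree \emph{thin} if it has fewer than $\gamma n$ terminal creations.

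Let us count the thin trees. At a given stage of the construction, call a particle \emph{active} if a terminal creation is still to occur on it or on one of its future descendants. There are never more than $\gamma n$ active particles, and the parent of each creation in $U$ is active. Record which roots are active. For each creation, record whether its parent is active and, if so, which of the two particles are active afterwards. There are at most $5^n$ such records. Given the record, at least $\kappa n/4$ parents are chosen among at most $\gamma n$ particles. The number of thin trees is therefore at most $5^n\gamma^{\kappa n/4}n^m$, and
$$\nu(\text{thin})\le C^n\gamma^{\kappa n/4}.$$
By \eqref{crude} and \eqref{cs}, thin trees contribute at most $C^n\gamma^{\kappa n/8}$ to $I_H$, with $C$ independent of $\gamma$. Fix $\gamma$ so that this is at most $e^{-Rn}$. We also require $D\ge4K_k/\gamma$. Then every history has at most $\gamma n/4$ hasty creations.

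\smallskip\noindent\emph{Step 3: expansion of $E_H$ down to time zero.}
Apply Lemma \ref{lem:rep}(c) on $[0,s]$ to each product in the definition of $E_H$. Use the same pruning for every $S$, with $a=A_k$ and $\ell=R_1n$, where $R_1\ge R_0+1$ is an integer. This is allowed for small $\e$, since $Q\ell\le QR_1J_k/V\le J_k$. By \eqref{w2}, the remainders contribute at most $C^ne^{-R_1n}$ to $I_H$, with $C$ independent of $R_1$. Fix $R_1$ so that this is at most $e^{-Rn}$.

In the complete terms use \eqref{init}, with independent samples: $Y$ for the factor $\tf_{|S|}$, and $Y_i$ for the factor $\tf_1(z_i)$. The complete part of $E_H$ takes the form
\begin{equation}\label{WS}
\sum_{m'}\int_{\mathrm{complete}}\EE\Big[\sum_{S\subset H}(-1)^{|H\setminus S|}\,W_S\Big]d\Lambda ,
\end{equation}
where the histories have roots $H$ and $m'$ creations in $[0,s]$, and $\EE$ refers to $Y$ and $(Y_i)_{i\in H}$. To describe $W_S$, call \emph{family} of $i\in H$ the root $i$ with its descendants in $[0,s]$. In the flow associated with $S$, the families in $S$ interact with each other, while each remaining family interacts only with itself. The weight $W_S$ is the product of the kernels $B$, of the values of $f_0$ at time zero, and of the indicators expressing the tests, the initial bound on speeds, and the exclusion of the relevant sample.

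Fix the history, the samples, and a set $S$ with $W_S\neq0$. Say that $i\in H$ is \emph{free} if its family stays at distance larger than $\e$ from all other families, and is at distance larger than $\e$ from $Y\cup Y_i$ at time zero. Adding a free root to $S$, or removing it from $S$, changes no trajectory, no test and no exclusion indicator. It therefore preserves $W_S$ and the set of free roots. Doing this with the smallest free root is an involution which reverses the sign in \eqref{WS}. Only the terms with no free root survive.

\smallskip\noindent\emph{Step 4: conclusion.}
Fix $S$ and $m'$. Join the histories in $[s,t]$ and in $[0,s]$ into a single history with $j$ roots, in which the particles outside $H$ are removed at time $s$. It has $\bar n\le R_2n$ particles, where $R_2=QR_1+1$. Let $\mathcal Y=Y\cup\bigcup_iY_i$. An \emph{encounter} occurs when two particles, interacting or not, are at distance at most $\e$. We do not count a parent and its child at the instant of creation.

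Suppose that the tree in $[s,t]$ is not thin, that $W_S\ne0$, and that no root is free. Then all speeds are at most $V$. Each terminal branch, continued down to time zero, contains a family. So it has an encounter, or it comes within distance $\e$ of $\mathcal Y$ at time zero. Discard the terminal creations which are hasty, and those whose branch has more than $R_3=4R_2/\gamma$ particles. Each class has at most $\gamma n/4$ elements. For a creation $u$ which is not hasty, the branch has no encounter in $[t_u-s_0,t_u]$, outside a null set.

Thus the history and the samples belong to the following set $\cA$: all speeds are at most $V$, and there are at least $\gamma n/2$ creations $u$ in $[s,t]$, with $B_u>0$ and with disjoint branches of at most $R_3$ particles, such that each branch
\begin{itemize}
\item has no encounter in $[t_u-s_0,t_u]$, and
\item has an encounter at a smaller time, or is within distance $\e$ of $\mathcal Y$ at time zero.
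\end{itemize}
By \eqref{cs}, the remaining contribution to $I_H$ is at most $C^n\max_{S,m'}(\nu\otimes\PP)(\cA)^{1/2}$. By Lemma \ref{lem:enc} below, this is at most $e^{-Rn}$ for small $\e$. This proves \eqref{goal}.
\end{proof}

\subsection{First encounters}\label{sec:enc}

\begin{lem}\label{lem:enc}
There are $C,c>0$ such that $(\nu\otimes\PP)(\cA)\le C^n\e^{cn}$ for small $\e$ and $n\le\e^{-1/50}$.
\end{lem}

\begin{proof}
The total mass of $\nu$ is at most $C^n$, by \eqref{w2} with $p=0$. On $\cA$, at least $\gamma n/6$ of the branches fall under one of the following three cases.

\smallskip\noindent\emph{Case 1: the branch has two creations within time $s_0$ of each other.}
Then $t_{i-1}-t_i\le s_0$ for at least $\gamma n/6$ indices. Lemma \ref{lem:w}(b) gives the bound $C^n(\bar ns_0)^{\gamma n/6}$.

\smallskip\noindent\emph{Case 2: the branch has no encounter.}
Each such branch has a particle within distance $\e$ of $\mathcal Y$ at time zero. These particles are more than $\e$ apart, so one point of $\mathcal Y$ accounts for at most $27$ of them. Hence $\mathcal Y$ has at least $q=\lceil\gamma n/162\rceil$ points in a set of volume $Cn\e^3$, which is determined by the history. By \eqref{init}, the $q$-th factorial moment density of $\mathcal Y$ is at most $(Cn\mu)^q$. The probability is thus at most $(Cn^2\e)^q$.

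\smallskip\noindent\emph{Case 3: the branch has an encounter, and its creations are more than $s_0$ apart.}
For each such branch select a pair of particles realizing its first encounter. If the partner lies in another of these branches, draw an arrow towards that branch. A graph with out-degrees at most one is $3$-colourable. So there are $r\ge\gamma n/18$ branches with no arrow between them. Label their creations $u_1,\dots,u_r$ so that the times of first encounter satisfy $\sigma_1\ge\dots\ge\sigma_r$. There are at most $n^r$ such lists. Fix a list, the tree and the creation times.

Let $F_i$ be the flow obtained as follows: for every $i'\ge i$, delete the parent of $u_{i'}$ at time $t_{u_{i'}}$ and omit that branch. We terminate $F_i$ if it ceases to be defined or if a speed exceeds $V$. This flow does not depend on the variables $(\omega,v)$ of the branches $i,\dots,r$. These branches have no encounter at times larger than $\sigma_i$. Hence $F_i$ gives the true positions of all other particles on $[\sigma_i,t]$, and also the state of the parent of $u_i$ at time $t_{u_i}^+$.

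Start the $i$-th branch from that state, and let it move with all encounters ignored. Let $\cA_i$ be the event that its velocity variables are at most $V$ in modulus, and that it either has an internal encounter, or comes within distance $\e$ of a trajectory of $F_i$ at a time $\le t_{u_i}-s_0$. Our history belongs to $\cA_1\cap\dots\cap\cA_r$, and $\cA_i$ does not depend on the variables of the branches $i+1,\dots,r$. We claim that, whatever the values of all other variables, the measure of $\cA_i$ in the variables of the $i$-th branch is at most
\begin{equation}\label{p}
\pi_\e=V^C\big(n\e^2/s_0^2\big)^{1/3}\le V^C\e^{3/50}.
\end{equation}
Granting this, we integrate over the branches in the order $r,r-1,\dots,1$. The resulting bound is $C^n\sum_{r\ge\gamma n/18}(n\pi_\e)^r$. Since $n\pi_\e\le\e^{1/30}$, the lemma follows.

To prove \eqref{p} we use an elementary estimate. Let $y$ be a $CV$-Lipschitz curve in $\TT^3$, defined on a subinterval of $[s_0,T]$. Then
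\begin{equation}\label{tube}
\big|\{\xi\in\R^3:\ |\xi|\le CV,\ \ |\sigma\xi-y(\sigma)|\le2\e\ \text{ in $\TT^3$ for some }\sigma\}\big|\le CV^4\e^2/s_0^2 .
\end{equation}
Indeed, on a grid of mesh $\e/V$, each value of $\sigma$ confines $\xi$ to at most $C(1+\sigma V)^3$ balls of radius $C\e/\sigma$. Summing over the grid gives \eqref{tube}.

In the branch, replace each velocity variable by the velocity $w$ relative to the parent. This change of variables is triangular with unit Jacobian. There are at most $R_3$ variables, each with $|w|\le CV$, and the Gaussian weight is at most one. So it suffices to estimate Lebesgue measure in a single pair $(\omega,w)$, at the cost of a factor $V^C$.

Consider a creation $u$ of the branch, with parent velocity $\eta$. Below $t_u$ its two particles have velocities $\zeta,\zeta_*$ given by
$$(\zeta,\zeta_*)=\begin{cases}\big(\eta+(w\cdot\omega)\omega,\ \eta+w-(w\cdot\omega)\omega\big)&\text{if } w\cdot\omega>0,\\ (\eta,\ \eta+w)&\text{if }w\cdot\omega<0.\end{cases}$$
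By Galilean invariance, a particle descending from the first of them is located, at time $t_u-\sigma$, at $x-\sigma\zeta+y(\sigma)$. Here $x$ is the position of the parent at $t_u$, and $y$ is a $CV$-Lipschitz curve depending only on the variables $(\omega,w)$ of the subsequent creations. For descendants of the second particle, replace $x,\zeta$ by $x+\e\omega,\zeta_*$.

For an internal encounter, let $u$ be the creation at which the lines of descent of the two particles separate. The encounter cannot occur within time $s_0$ of $t_u$, because no other creation of the branch occurs in that interval and the two particles of $u$ move apart. By \eqref{tube}, $\zeta_*-\zeta$ lies in a set of volume at most $CV^4\e^2/s_0^2$. For fixed $\omega$ this vector is $w$ or its mirror image, so the same bound holds for $w$.

For an encounter with $F_i$, take $u=u_i$, for which $w\cdot\omega>0$. There are at most $R_3\bar n$ possible pairs of particles. By \eqref{tube}, one of the vectors $(w\cdot\omega)\omega$ and $w-(w\cdot\omega)\omega$ lies in a set of volume $\upsilon\le CV^4n\e^2/s_0^2$, which does not depend on $(\omega,w)$. Under $dw\,d\omega$ restricted to $|w|\le CV$, both vectors have density at most $CV^2|\xi|^{-2}$. The measure is thus at most $CV^2\upsilon^{1/3}$. This proves \eqref{p}.
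\end{proof}

\subsection{Probability of an erasure}\label{sec:prob}

So far $K_k$ was arbitrary. We now choose it in terms of $A_k$. The constants are thus determined in the order $A_0,K_0,A_1,K_1,\dots$

Put $r_0=3Vs_0$ and $w_0=\e^{4/5}$. Two particles form a \emph{slow pair} if their distance is at most $r_0$ and their relative speed is at most $w_0$. Let $\mathcal B_k$ be the set of positive histories in the $k$-th window with two roots and $n\le L$ particles, which have all speeds at most $V$, no slow pair, at most $\e^{-1/19}$ collisions, and at least $K_k$ hasty creations.

\begin{lem}\label{lem:hasty}
Assume \eqref{Hk}. If $K_k$ is large enough in terms of $A_k$, $\beta$, $T$ and $\lambda$, then for small $\e$
$$\sum_{n\le L}\int_{\mathcal B_k}\prod_iB_i\ \tf_n(k\tau,Z_n(k\tau))\,d\Lambda\le\e^3e^{-\frac\beta4\En(Z_2)} .$$
\end{lem}

\begin{proof}
Given the first $i-1$ creations, continue the flow below $t_{i-1}$ with no further creation, where $t_0=t$. Stop when a slow pair appears, a speed exceeds $V$, or the number of collisions exceeds $\e^{-1/19}$. Let $\Theta_i$ be the set of times before this stop at which two particles are within distance $r_0$, together with the intervals $[t_{i-1}-s_0,t_{i-1}]$ and $[k\tau,k\tau+s_0]$. Between consecutive collisions, a given pair comes within distance $r_0$ at most $CV$ times, and each passage lasts at most $2r_0/w_0$. Hence
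$$|\Theta_i|\le2s_0+C\e^{-1/19}L^2Vr_0/w_0\le\e^{1/25}.$$

Suppose that the $i$-th creation is hasty, that $t_i>k\tau+s_0$, and that no creation occurs in $[t_i-s_0,t_i)$. Then one of its two particles collides, within time $s_0$, with a third particle which was already present. At time $t_i$ that particle was within distance $2\e+2Vs_0\le r_0$ of the parent. So in all cases a hasty creation $i$ has $t_i\in\Theta_i$ or $t_{i+1}\in\Theta_{i+1}$.

By Lemma \ref{lem:w}(b), the histories of $\mathcal B_k$ with $n$ particles have $\nu$-measure at most $C^n(L\e^{1/25})^{K_k/2}$. By \eqref{Hk} and \eqref{cs}, the sum in the statement is at most
$$L\,(CA_k)^{L}\,(L\e^{1/25})^{K_k/4}\,e^{-\frac\beta4\En(Z_2)} .$$
The factor $(CA_k)^L$ is a negative power of $\e$ which does not depend on $K_k$. The lemma follows.
\end{proof}

Fix the $K_k$ according to this lemma. Then \eqref{Hk} holds up to $k=k_*$. We show that
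\begin{equation}\label{PG}
\PP(\cG^c)\le CV^2\e .
\end{equation}
Consider the following events in the trimmed gas. In each case we bound the expected number of occurrences by Lemma \ref{lem:rep}(a),(b). The rate of collisions carries the factor $\mu^2\e^2=\mu$.

\begin{itemize}
\item[(1)] \emph{An initial speed exceeds $V$, or a colliding pair has $\En>V^2$.} By \eqref{Hk}, the probability is at most $C\mu e^{-\beta V^2/4}$.

\item[(2)] \emph{A pair about to collide has a window cluster with more than $L$ particles.} By \eqref{adm} and Proposition \ref{prop} with $j=2$, the probability is at most $C\mu2^{-L}\le\e$.

\item[(3)] \emph{A slow pair appears.} It may be present at time zero. It may be formed by free flight across the distance $r_0$. Finally, it may be formed when one of its particles collides with a third one. By \eqref{Hk} with $j=2,3$, the probability is at most
$$C\big(\mu^2r_0^3w_0^3+\mu^2r_0^2w_0^4+\mu^3\e^2r_0^3w_0^3\big)\le CV^2\e .$$

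\item[(4)] Divide each window into short intervals, of length between $\frac12\e^{1/20}$ and $\e^{1/20}$. The event is that \emph{a pair about to collide has a backward cluster with at least $100$ particles in the current short interval.} This cluster has at most $2L$ particles. By \eqref{Hk} and \eqref{w2}, the probability is at most $\mu\sum_{n\ge100}C^n\e^{(n-2)/20}\le\e$.

\item[(5)] \emph{A pair about to collide has its window cluster in $\mathcal B_k$.} By Lemma \ref{lem:hasty}, the probability is at most $C\e$.
\end{itemize}

Suppose that none of these events occurs. We use the theorem of Burago, Ferleger and Kononenko \cite{BFK}: the number of collisions of $n$ identical hard spheres in $\R^3$ is bounded by a constant depending only on $n$. As in \cite{DHM2}, it applies on the torus over short times. Consider the latest collision of a given particle in a short interval. The corresponding cluster has fewer than $100$ particles, and it lies in a ball of radius $CV\e^{1/20}$. Between creations it moves as an isolated system. So each particle has at most $C$ collisions in each short interval.

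It follows that the window cluster of a pair about to collide has at most $L$ particles, at most $CL\e^{-1/20}\le\e^{-1/19}$ collisions, and no slow pair. Since it is not in $\mathcal B_k$, it has fewer than $K_k$ hasty creations. The collision itself adds one creation, so the test is passed. This proves \eqref{PG}.

\subsection{Conclusion}\label{sec:end}

On $\cG$ the trimmed gas coincides with the hard-sphere gas. Therefore
\begin{equation}\label{dom}
0\le\PP(\cG)\,g_j^\e\le\tf_j,\qquad\big\|\tf_j(t)-\PP(\cG)\,g_j^\e(t)\big\|_{L^1}\le\EE\big[(N/\mu)^j\,\mathbf 1_{\cG^c}\big].
\end{equation}
The last quantity tends to zero, by \eqref{PG} and because $N/\mu$ has bounded moments. Since $b_{k_*}=\beta/2$ and $J_{k_*}\ge\e^{-1/100}$, the bound \eqref{main} follows from \eqref{Hk} with $a=2A_{k_*}$.

Lemma \ref{lem:conv} and \eqref{dom} give the one-sided uniform convergence. The set $\{Z_j:(T,Z_j)\in\Omega_j\}$ is open and has full measure. Together with the Gaussian bounds, this gives convergence in $L^1$, uniformly in $t$. Convergence in $L^p$ follows by interpolation with \eqref{main}. \qed

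\begin{proof}[Proof of Corollary \ref{cor}]
On $\cG$, a backward cluster has at most $L^{k_*}$ particles, by \eqref{adm}. So we may assume $Q\le k\le L^{k_*}\le J_{k_*}$, where $Q$ is the pruning constant for $a=A_{k_*}$. Let $\ell=\lfloor k/Q\rfloor$. The roots with $1+|v|^2>\ell$ contribute at most $Ce^{-\beta\ell/4}$. For the other roots, a cluster with at least $k$ creations begins with a stopped history. By Lemma \ref{lem:rep}(b) and Lemma \ref{lem:prune}, these contribute at most $Ce^{-\ell}$.
\end{proof}

\section{Proof of Theorem \ref{thm:eq}}\label{sec:eq}

The argument of \cite{PS} deduces a bound on clusters from a bound on correlation functions. We show that near equilibrium the implication can also be reversed, so that the two bounds sustain each other. No particle is erased in this section.

Let $X$ be the configuration at time $t$. For any configuration let $F$ be the product of $f_0$ over its particles. By \eqref{gc} and Liouville's theorem,
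\begin{equation}\label{ratio}
f_j^\e(t,Z_j)=\EE\left[\mathbf 1_{\{Z_j\text{ does not overlap }X\}}\ \frac{F\big(\Phi^{-t}(X\cup Z_j)\big)}{F(\Phi^{-t}X)}\right].
\end{equation}
Run the two backward flows in \eqref{ratio} side by side. Define a growing set $\mathcal D$ of particles, which at time $t$ consists of the $j$ inserted ones. A particle joins $\mathcal D$ when it collides with a member of $\mathcal D$ in either flow. Particles outside $\mathcal D$ have the same trajectory in both flows. Let $|\mathcal D|$ be the cardinality at time zero, and set $|\mathcal D|=0$ in case of overlap. By conservation of energy and the assumption on $f_0$,
\begin{equation}\label{damage}
f_j^\e(t,Z_j)\le M_\beta^{\otimes j}(Z_j)\ \EE\,e^{2\delta|\mathcal D|}.
\end{equation}

The bound \eqref{eqbound} holds at time zero. Suppose that it holds up to time $s<T$. Then $f_n^\e(s)\le a_0^ne^{-\frac34\beta\En}$ for all $n$, with $a_0=\max(1,e(\beta/\pi)^{3/2})$. Apply Lemma \ref{lem:rep}(b) and \eqref{w2} with $\lambda=\min(1,\beta/4)$. We find $h_0=h_0(\beta)>0$ such that
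\begin{equation}\label{weak}
f_n^\e(\sigma)\le a^ne^{-\frac\beta2\En}\quad\text{for all $n$ and all }\sigma\le s+h_0,\qquad a=2ea_0 .
\end{equation}

Let $t\le\min(s+h_0,T)$. We describe the first $m$ additions to $\mathcal D$ by a history, in which the choice of a parent also specifies one of the two flows. These variables determine the motion of the members of $\mathcal D$ in both flows. In particular they determine the state of the $m$ added particles in the flow of $X$, just below time $t_m$. This state has energy $\sum_i|v_{j+i}|^2$.

Given the previous variables, each added particle is parametrized by its entrance through a moving sphere of radius $\e$. The flow of the added particles preserves volume. So the Jacobian of the parametrization is again $\e^{2m}\prod|B_i|$. By \eqref{weak} and the argument of Lemma \ref{lem:rep}(a), the law of the first $m$ additions is dominated by $a^m\prod|B_i|\,d\nu$.

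The choice between the two flows only doubles $C_0$ in Lemma \ref{lem:w}. Lemma \ref{lem:prune} therefore gives
$$\PP\big(|\mathcal D|>Q\ell\big)\le e^{-\ell}\qquad\text{for all integers }\ell\ge\ell_0:=\lceil j+\En(Z_j)\rceil .$$
Since $a$ depends only on $\beta$, we can fix $C=C(\beta)$ so that $16Q\le e^{C(1+T)}$. The tail bound yields $\EE\,e^{|\mathcal D|/(2Q)}\le e^{\ell_0/2}+3\le e^{2\ell_0}$. As $4\delta Q\le1$, Jensen's inequality gives
$$\EE\,e^{2\delta|\mathcal D|}\le e^{8\delta Q\ell_0}\le e^{\theta(j+\En(Z_j))}.$$
By \eqref{damage}, the bound \eqref{eqbound} extends up to $\min(s+h_0,T)$. The step $h_0$ is fixed, so we reach $T$. The convergence follows as in Lemma \ref{lem:conv}, after decreasing $\beta$ if necessary. \qed

\section*{Appendix: Proof of Lemmas \ref{lem:w} and \ref{lem:prune}}

\noindent\emph{Lemma \ref{lem:w}.} Put $x=\sum_i|v_{j+i}|^2$. At any time, the squared speeds of the particles present add up to at most $\En+x$. By H\"older's inequality, for $p\le2$,
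$$\sum_{k_i}|B_i|^p\le n\Big(2|v_{j+i}|^2+2\,\frac{\En+x}n\Big)^{p/2}\le2n\,(1+|v_{j+i}|^2)\Big(1+\frac xn\Big)\Big(1+\frac\En n\Big)^{p/2}.$$
We sum over $k_m,\dots,k_1$ in this order. Since $m\le n$, we have $(1+x/n)^m\le C^me^{\beta x/4}$. The Gaussian integrals then factorize and give \eqref{w1}. To get \eqref{w2}, use $|\mathcal T|\le u^m/m!$, $n^m/m!\le e^n$, and
$$(1+\En/n)^{pm/2}\le\lambda^{-pm/2}(1+\lambda\En/n)^{n}\le\lambda^{-pm/2}e^{\lambda\En}.$$

For (b), fix the $q$ constrained indices, in at most $2^m$ ways. Integrate from the last creation to the first. At each stage the bound obtained so far is a nondecreasing function of $t_i$. So a constrained integration is at most $\rho$ times the value of that bound at $t_{i-1}$. The result is
$$(Cn)^m\rho^q\,\frac{T^{m-q}}{(m-q)!}\le C^n(n\rho)^q .$$

\medskip
\noindent\emph{Lemma \ref{lem:prune}.} Write $m_i=2^i\ell$. A history stopped in the $r$-th interval has $m_r$ creations there, and $l_i<m_i$ creations in the $i$-th interval for $i<r$. Hence $n+\En\le2m_r$. By \eqref{w1}, the weight of these histories is at most
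$$\frac{(2C_0ah\,m_r)^{m_r}}{m_r!}\prod_{i<r}\ \sum_{l<m_i}\frac{m_r^{\,l}}{l!},$$
where we used $2C_0ah=(4e^3)^{-1}\le1$. The inner sum is at most $(em_r/m_i)^{m_i}$, and
$$\prod_{i<r}\big(e\,2^{r-i}\big)^{m_i}\le(4e)^{m_r}.$$
The first factor is at most $(4e^2)^{-m_r}$. So the weight is at most $e^{-m_r}$, and $\sum_{r\ge1}e^{-2^r\ell}\le e^{-\ell}$. \qed

\begin{thebibliography}{99}

\bibitem{Alexander} R.~K. Alexander, \emph{The infinite hard sphere system}, Ph.D. thesis, University of California, Berkeley, 1975.

\bibitem{APST} K. Aoki, M. Pulvirenti, S. Simonella and T. Tsuji, Backward clusters, hierarchy and Wild sums for a hard sphere system in a low-density regime, \emph{Math. Models Methods Appl. Sci.} {\bf25} (2015).

\bibitem{BLLS} H. van Beijeren, O.~E. Lanford, J.~L. Lebowitz and H. Spohn, Equilibrium time correlation functions in the low-density limit, \emph{J. Stat. Phys.} {\bf22} (1980).

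\bibitem{BGSR} T. Bodineau, I. Gallagher and L. Saint-Raymond, The Brownian motion as the limit of a deterministic system of hard-spheres, \emph{Invent. Math.} {\bf203} (2016).

\bibitem{BGSS} T. Bodineau, I. Gallagher, L. Saint-Raymond and S. Simonella, Derivation of the Boltzmann equation from hard-sphere dynamics (after Y. Deng, Z. Hani, and X. Ma), S\'eminaire Bourbaki no.~1247, arXiv:2602.04407.

\bibitem{BFK} D. Burago, S. Ferleger and A. Kononenko, Uniform estimates on the number of collisions in semi-dispersing billiards, \emph{Ann. of Math.} {\bf147} (1998).

\bibitem{CIP} C. Cercignani, R. Illner and M. Pulvirenti, \emph{The Mathematical Theory of Dilute Gases}, Springer, 1994.

\bibitem{DHM1} Y. Deng, Z. Hani and X. Ma, Long time derivation of the Boltzmann equation from hard sphere dynamics, arXiv:2408.07818.

\bibitem{DHM2} Y. Deng, Z. Hani and X. Ma, Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory, arXiv:2503.01800.

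\bibitem{DJW} Y. Deng, N. Jiang and Y. Wu, Long time derivation of the Boltzmann equation from dynamics of short-range potentials, arXiv:2611.20208.

\bibitem{IP} R. Illner and M. Pulvirenti, Global validity of the Boltzmann equation for two- and three-dimensional rare gas in vacuum: erratum and improved result, \emph{Comm. Math. Phys.} {\bf121} (1989).

\bibitem{Lanford} O.~E. Lanford, Time evolution of large classical systems, in \emph{Dynamical Systems, Theory and Applications}, Lecture Notes in Physics {\bf38}, Springer, 1975.

\bibitem{OAI} OpenAI, The Boltzmann--Grad limit for stable radial potentials on regular kinetic intervals, preprint, github.com/openai/math, 2026.

\bibitem{PS15} M. Pulvirenti and S. Simonella, On the evolution of the empirical measure for the hard-sphere dynamics, \emph{Bull. Inst. Math. Acad. Sin.} {\bf10} (2015).

\bibitem{PS17} M. Pulvirenti and S. Simonella, The Boltzmann--Grad limit of a hard sphere system: analysis of the correlation error, \emph{Invent. Math.} {\bf207} (2017).

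\bibitem{PS} M. Pulvirenti and S. Simonella, On the cardinality of collisional clusters for hard spheres at low density, arXiv:2005.09962.

\end{thebibliography}

\end{document}
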